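# The isomorphism problem for two-dimensional Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sartori proved that an Artin group determines the girth of its defining graph. We prove that it determines the whole labelled graph up to twists, provided the graph has no spherical triangle. This covers every graph of girth at least 4. It solves the isomorphism problem for two-dimensional Artin groups, with arbitrary labels, within the class of all Artin groups.

## 1. Introduction

Let Γ be a finite simplicial graph with vertex set $S$, in which each edge $\{s,t\}$ has a label $m_{st}\ge2$. The Artin group $A_\Gamma$ is generated by $S$, with a relation $sts\cdots=tst\cdots$ ($m_{st}$ letters on each side) for each edge. Adding the relations $s^2=1$ gives the Coxeter group $W_\Gamma$.

A triangle with labels $p,q,r$ is *spherical* if $1/p+1/q+1/r>1$, and *Euclidean* if the sum is 1. We call Γ *two-dimensional* if it has no spherical triangle.

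Suppose that $\{s,t\}$ is an edge with odd label and that $S\setminus\{s,t\}=K\sqcup L$, with no edge between $K$ and $L$. A *twist* interchanges $s$ and $t$ as endpoints of all edges from $L$ to $\{s,t\}$, keeping the labels. Graphs related by twists and labelled isomorphisms are *twist equivalent*. They define isomorphic Artin groups [BMMN]. Whether the converse holds is a problem of Charney [Ch, Problem 28].

### Previous results

- The isomorphism problem is solved for right-angled Artin groups [Ba, Dr], and within the class of spherical and affine Artin groups [Pa, HNRSV].
- For graphs with all labels at least 3, it was solved by Vaskou [V] and Martin–Vaskou [MV], following Crisp [Cr].
- For general two-dimensional graphs, Vaskou [V] classified the dihedral Artin subgroups and obtained invariants, such as the number of edges with each label $m\ge3$. Under extra hypotheses he also recovered $W_\Gamma$. His method does not reach vertices all of whose edges have label 2.
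- Jones–Mangioni–Sartori [JMS] showed that the isomorphism types of the Artin groups of the blocks of Γ are invariants.
- Sartori [S] proved that the girth of Γ is an invariant of $A_\Gamma$, and that Artin groups of cycles are rigid among Artin groups of cycles. He also introduced the *weighted girth*, which is the girth after subdividing each edge of label at least 3. He proved it invariant among two-dimensional Artin groups with $W_\Gamma$ hyperbolic. He asked whether the weighted girth and the numbers of vertices and edges are invariants in general.

### New results

**Theorem A.** *Let Γ be two-dimensional and let Λ be any labelled graph. Then $A_\Gamma\cong A_\Lambda$ if and only if Γ and Λ are twist equivalent. In particular, it is decidable whether $A_\Gamma\cong A_\Lambda$.*

A *reflection* is a conjugate of $s^{\pm1}$ with $s\in S$. An edge is *large* if its label is at least 3. A *dihedral parabolic* is a conjugate of $\langle s,t\rangle$, where $\{s,t\}$ is a large edge. Most of the paper proves the following.

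**Theorem B.** *If Γ is two-dimensional and $A_\Gamma\cong A_\Lambda$, then some isomorphism $A_\Gamma\to A_\Lambda$ maps the reflections onto the reflections and the dihedral parabolics onto the dihedral parabolics.*

An arbitrary isomorphism need have neither property. Theorem A follows from Theorem B and the Twist Conjecture for Coxeter groups, proved by Fioravanti [F]. For triangle-free graphs, an earlier theorem of Przytycki [Pr] suffices in place of [F].

**Corollary C.** *Let $A_\Gamma\cong A_\Lambda$ be arbitrary Artin groups. Then either both graphs contain a spherical triangle, or all of the following hold.*

1. *The graphs have the same number of vertices, and the same number of edges of each label.*
2. *For every labelled cycle $C$, they have the same number of induced subgraphs isomorphic to $C$.*
3. *They have the same weighted girth.*
4. *If Γ is a cycle, or has only even labels, or more generally has no odd edge whose two endpoints together separate their component, then $\Gamma\cong\Lambda$.*

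In the first alternative both girths equal 3. Thus Sartori's invariance theorem is the case of shortest cycles in (2), and his questions are answered in dimension two. We make no further claim about graphs with a spherical triangle.

**Sources of ideas.** Passing to the Coxeter group is Vaskou's strategy. Studying centralisers through the Deligne complex follows [Cr, MP1, MP2, V, MV]. Section 5.2 adapts the splitting arguments of [JMS]. The automorphisms in Section 5.3 are modelled on transvections and partial conjugations of right-angled Artin groups [La].

## 2. Background

Write $G=A_\Gamma$ and $A_X=\langle X\rangle$ for $X\subseteq S$. Centralisers in $G$ are denoted $C(\cdot)$. The *height* $\operatorname{ht}\colon G\to\mathbb Z$ sends each generator to 1. An element $g\ne1$ is *big* if $C(g)$ contains a non-abelian free group.

The set of neighbours of $s$ is $\operatorname{lk}(s)$, and a *leaf* is a vertex of degree one. A set $X\subseteq S$ is *discrete* if it spans no edge. For $X\neq\emptyset$, let $X^\perp$ be the set of vertices joined to every vertex of $X$ by an edge of label 2. If Γ is two-dimensional, then $X^\perp$ is discrete.

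We use the following known facts.

**(B1)** $A_X$ is the Artin group of the subgraph induced on $X$, and $A_X\cap A_Y=A_{X\cap Y}$ [vdL]. Two generators are conjugate exactly when a path of odd edges joins them. The abelianisation of $G$ is free abelian on the conjugacy classes of generators.

**(B2)** Γ is two-dimensional if and only if $G$ contains no $\mathbb Z^3$. In that case $G$ is torsion-free ([CD]; see [V, §2.1]).

**(B3)** Let $DA_m=\langle s,t\rangle$ be the Artin group of an edge of label $m\ge3$. Put $m'=m$ for odd $m$, and $m'=m/2$ for even $m$. The centre is generated by $z=(st)^{m'}$. The central quotient is $\mathbb Z/m'*\mathbb Z/2$ for odd $m$ and $\mathbb Z/m'*\mathbb Z$ for even $m$, with $st$ generating the first factor. So $DA_m$ determines $m$, and is not of the form $\mathbb Z\times F$ with $F$ free. For $k\ne0$, the centraliser of $s^k$ in $DA_m$ is $\langle s,z\rangle\cong\mathbb Z^2$ [Cr, Lemma 7].

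**(B4)** [MP2, §3]. Suppose $m=m_{st}$ and $s^{k_1}t^{k_2}\cdots t^{k_{2m}}=1$, with all $k_i\ne0$. If $m=2$, the exponent sequence has the form $(k,l,-k,-l)$. If $m\ge3$, it is a cyclic permutation of
$$(k,\underbrace{1,\dots,1}_{m-1},-k,\underbrace{-1,\dots,-1}_{m-1}).$$

*Until the end of Section 3, Γ is connected and two-dimensional, with at least two vertices.*

**(B5)** The *Deligne complex* $D$ is the realisation of the poset of cosets $h$, $h\langle s\rangle$ and $hA_{st}$, where $\{s,t\}$ is an edge. We say that these vertices have *rank* 0, 1, 2 and *type* $\emptyset$, $s$, $\{s,t\}$, respectively. The vertex $hA_{st}$ has *label* $m_{st}$.

Make each triangle $(h,h\langle s\rangle,hA_{st})$ Euclidean, with angle $\pi/2$ at $h\langle s\rangle$, angle $\pi/(2m_{st})$ at $hA_{st}$, and side $[h,h\langle s\rangle]$ of length 1. Then $D$ is a complete CAT(0) space [CD], and every element of $G$ is elliptic or hyperbolic [Br].

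The link of a rank 0 vertex is Γ, where an edge of label $m$ has length $\pi-\pi/m$. The link of a rank 1 vertex is the complete bipartite graph on its neighbours of ranks 0 and 2, with edges of length $\pi/2$. Points with non-trivial stabiliser lie on edges joining ranks 1 and 2. The stabiliser of such an edge is generated by a reflection.

**(B6)** [MP1, §4], [MV, §2]. For a reflection $r$ and $k\neq0$, the set $\operatorname{Fix}(r^k)=\operatorname{Fix}(r)$ is a tree $T_r$, whose stabiliser is $C(r)=C(r^k)$. Every other non-trivial elliptic element fixes just one point, a vertex of rank 2.

Cut every even edge of Γ at its midpoint, and let $\Gamma_s$ be the component containing $s$. Its *marked points* are the midpoints of its odd edges and its cut ends. Each carries the label of its edge. The group $C(s)/\langle s\rangle$ acts on $T_s$ with quotient $\Gamma_s$. The rank 2 vertices lie over the marked points and have infinite cyclic stabilisers. All other points have trivial stabilisers.

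**Lemma 2.1.**

(a) *For $s\in S$ we have $C(s)=\langle s\rangle\times F$, where $F$ is free of rank at least the number of marked points of $\Gamma_s$. So vertices of degree at least 2 are big, and a big reflection generates the centre of its centraliser. If all edges at $s$ have label 2, then $C(s)=\langle s\rangle\times A_{\operatorname{lk}(s)}$.*

(b) *A reflection in $A_{st}$ is conjugate in $A_{st}$ to $s^{\pm1}$ or $t^{\pm1}$. Commuting reflections in a dihedral parabolic are equal or mutually inverse.*

(c) *Let $g$ be big and fix a vertex with stabiliser $P$. Then either $g$ is a power of a reflection, or $P$ is a dihedral parabolic and $C(g)=P$. In both cases $\operatorname{ht}(g)\ne0$.*

(d) *Every dihedral parabolic is the centraliser of its centre. Conjugacy classes of dihedral parabolics correspond bijectively to large edges.*

*Proof.* (a) The height splits off $\langle s\rangle$. The rest is Bass–Serre theory applied to (B6).

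(b) If $T_r$ contains the vertex $A_{st}$, it contains an edge at that vertex. This gives the first claim. If $r,r'$ commute and have height 1, then $\langle r,z\rangle=\langle r',z\rangle$ by (B3), so $r'=r^{\pm1}z^j$. Since $\operatorname{ht}(z)\geq4$, we get $r'=r$.

(c) If $g$ is not a power of a reflection, it has a single fixed point, so $C(g)\le P$. Hence $P$ is a dihedral parabolic. By (B3), its non-central elements have abelian centralisers in $P$. So $g$ is central in $P$.

(d) By (B3), (B6) and (b), the generator of the centre is not a power of a reflection, so (c) applies. A dihedral parabolic is not cyclic, so it fixes exactly one vertex. This gives the last claim. ∎

## 3. Big hyperbolic elements

Let $g$ be hyperbolic. The union of its axes splits as $\operatorname{Min}(g)=T\times\mathbb R$, and $C(g)$ acts by isometries of $T$ and translations of $\mathbb R$ [BH, II.6.8]. As $D$ is two-dimensional, $T$ is an $\mathbb R$-tree [V, §3]. Call the lines $\{p\}\times\mathbb R$ *horizontal*.

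Let $\tau\colon C(g)\to\mathbb R$ be the translation homomorphism. It vanishes on elliptic elements. An element of $\ker\tau$ that fixes a point of $T$ fixes the corresponding line pointwise. So (B5) gives:

(∗) *In $\ker\tau$, the stabiliser of a point of $T$ is cyclic, and only the identity fixes two points of $T$.*

By invariance of domain, a flat plane in $D$ is a subcomplex. So is a flat strip whose boundary lies in the 1-skeleton.

### 3.1. Plain elements

Consider a word $x_1^{k_1}\cdots x_n^{k_n}$ with $n\ge2$, all $k_i\ne0$, and $x_i\ne x_{i+1}$ cyclically. Suppose that its *support* $X=\{x_1,\dots,x_n\}$ is discrete. We call such a word, and any conjugate of it, *plain*.

**Lemma 3.1.** *Let $g$ be a plain word with support $X$.*

(a) *The element $g$ is hyperbolic and $C(g)=\langle g_0\rangle\times A_{X^\perp}$, where $\langle g_0\rangle$ is the centraliser of $g$ in the free group $A_X$.*

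(b) *Every reflection in $C(g)$ is conjugate to $u^{\pm1}$ for some $u\in X^\perp$.*

*Moreover, the following hold for every discrete set $X$ with $|X|\ge2$.*

(c) *$C([A_X,A_X])=C(A_X)=A_{X^\perp}$.*

(d) *If $[A_X,A_X]$ is conjugate into $A_N$, with $N$ discrete, then $X\subseteq N$.*

*Proof.* The $g$-periodic edge path $\ell$ through $1,\langle x_1\rangle,x_1^{k_1},x_1^{k_1}\langle x_2\rangle,\dots$ is a local geodesic, by the description of links. So it is an axis of $g$.

*Claim. A line $\ell'$ that is parallel to $\ell$ and consists of edges joining ranks 0 and 1 has the form $y\ell$, with $y\in A_{X^\perp}$.*

Suppose $\ell'\ne\ell$, and consider the flat strip between them. At a rank 0 vertex of $\ell$, the link of the strip is a path of length π between two vertices of Γ. It therefore consists of two edges of label 2, with some middle vertex $u$. At a rank 1 vertex of $\ell$, the link of the strip passes through just one rank 2 vertex. So $u$ is the same all along $\ell$, and $u\in X^\perp$.

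Thus the strip begins with a row of unit squares $(h,h\langle x\rangle,hA_{xu},h\langle u\rangle)$, one for each edge $[h,h\langle x\rangle]$ of $\ell$. The far side of this row contains rank 2 vertices, so it is not $\ell'$, and the strip continues. Across the edge $[h\langle u\rangle,hA_{xu}]$ lies the square with rank 0 vertex $hu^k$, for some $k\ne0$.

Consecutive edges give the same $k$. At $h\langle u\rangle$ this holds because the link in the strip is a 4-cycle. At $hA_{xu}$ it holds by (B4). Since $u$ commutes with $A_X$, the second row ends at $u^k\ell$. The claim follows by induction on the width.

(a) For $c\in C(g)$, the claim gives $c\ell=y\ell$ with $y\in A_{X^\perp}$. Then $y^{-1}c$ is a rank 0 vertex of $\ell$, so it lies in $A_X$. It commutes with $g$, which proves (a).

(b) A reflection in $C(g)$ lies in $\ker\tau=A_{X^\perp}$. It is not plain, so it is conjugate to a power of a generator of this free group. The height shows that the exponent is $\pm1$.

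For the rest, write $X=\{x_1,\dots,x_n\}$ and take $g=x_1\cdots x_nx_1^{-1}\cdots x_n^{-1}\in[A_X,A_X]$.

(c) By (a), $C([A_X,A_X])\le A_X\times A_{X^\perp}$. The centraliser of $[A_X,A_X]$ in $A_X$ is trivial.

(d) Being hyperbolic, $g$ is conjugate to a plain word with support in $N$. By the claim, the axis constructed for that word is a translate of $\ell$. Comparing types of rank 1 vertices gives $X\subseteq N$. ∎

### 3.2. Tiles

Now let $g$ be big and hyperbolic, and put $E=C(g)$. If $E$ fixed a point or an end of $T$, then $[E,E]$ would be cyclic by (∗). The same applies to subgroups of index two, so $E$ preserves no line either. Hence the union $T_0\subseteq T$ of the axes of elements of $E$ is the unique minimal invariant subtree [CM], and it is not a line. Every segment of $T_0$ extends to a line, and every line in $T_0$ contains a branch point.

Put $Y=Y(g)=T_0\times\mathbb R$. A *flat of $Y$* is the product of a line of $T_0$ with $\mathbb R$. A *branch line* is the horizontal line over a branch point. Thus $Y$ is a convex $E$-invariant subcomplex, any two of its points lie in a flat of $Y$, and every such flat contains a branch line.

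The link of a rank 0 vertex $h$ in a flat is a cycle of length $2\pi$ in Γ. This cycle is either a Euclidean triangle or a square with all labels 2. We call the star of $h$ in the flat the *tile* centred at $h$. It is a Euclidean polygon. It has a side of type $s$ for each vertex $s$ of the cycle, and a corner of angle $\pi/m$ for each edge of label $m$.

Links of rank 1 vertices in a flat are 4-cycles. So tiles meet along whole sides, and the cycles of two tiles sharing a side of type $s$ have the same two edges at $s$. A Euclidean triangle is determined by two of its edges, and has at most one label 2. Consequently, either all tiles of $Y$ are squares, or all come from one Euclidean triangle $\Delta\subseteq\Gamma$. In the second case we call $g$ *exotic*.

**Lemma 3.2.** *A big hyperbolic element is plain or exotic.*

*Proof.* Suppose the tiles are squares. A branch line consists of edges lying in at least three triangles. An edge joining ranks 0 and 2 lies in only two triangles of $D$. So in a flat of $Y$ the horizontal direction is parallel to sides of the tiles.

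Conjugate so that 1 is the centre of a tile. The horizontal line through 1 crosses a row of tiles whose top sides all have the same type $u$. The types of the sides it crosses lie in the discrete set $\{u\}^\perp$, and consecutive ones differ. Reading along this $g$-invariant line from 1 to $g$ expresses $g$ as a plain word. ∎

### 3.3. Exotic elements

The subgroups $DA_4$ below are those of [V, Theorem D]. We also need the centralisers that are products, so we give a full proof.

**Proposition 3.3.** *Let $g$ be exotic, with triangle Δ, and let $E=C(g)$.*

(a) *$\operatorname{ht}(g)\ne0$.*

(b) *There are $r_0,r_1\in E$, conjugate to vertices of Δ and freely generating a free group, such that every reflection in $E$ is conjugate to $r_0^{\pm1}$ or $r_1^{\pm1}$.*

(c) *Either $E\cong DA_4$, or the following holds: $\Delta=\{a,b,c\}$ with $m_{ac}=2$ and $m_{ab}=m_{bc}=4$, and $E=\langle w\rangle\times\langle r_0,r_1\rangle$, where $w,r_0,r_1$ are conjugate to $abcb,a,c$ respectively.*

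(d) *$E$ contains an exotic element $g'$ that is not central in $E$. In the second case of (c), we can take $C(g')\cong DA_4$.*

*Proof.* **Step 1: exponents.** In a flat of $Y$, adjacent tiles are mirror images, so they form the Coxeter tiling of type Δ. Its *walls* are the lines made of sides of tiles. An edge joining ranks 0 and 1 lies in only two triangles of $Y$, so branch lines are walls. Call the non-horizontal walls *transverse*.

A crossing from the tile centred at $h$ to the adjacent tile centred at $hs^k$ has *exponent* $k$. Going round a corner of label $m$ gives a relation as in (B4). There $k_{i+m}=-k_i$, and these two entries cross the same wall in opposite directions. So all crossings of a given wall in a given direction have the same exponent. Note also that the signs around a corner form two blocks of length $m$.

There are five possibilities for the horizontal direction.

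| Case | Δ | Labels of successive corners on a horizontal wall |
|---|---|---|
| 1 | (3,3,3) | 3, 3, 3, … |
| 2 | (2,4,4) | 4, 4, 4, … |
| 3 | (2,4,4) | 4, 2, 4, 2, … |
| 4 | (2,3,6) | 6, 2, 6, 2, … |
| 5 | (2,3,6) | 6, 3, 2, 3, 6, … |

Let $\ell_0$ be a horizontal wall and $\ell_1$ the next one above it. The tilings have the following property.

(†) *If $I\subset\ell_0$ is the segment between two successive corners of maximal label, then some corner $u\in\ell_1$ of maximal label is joined by walls to all corners in $I$.*

In Case 1, take the apex of the tile on $I$. In Case 2, take the corner directly above an endpoint of $I$. In Cases 3–5, take the corner directly above the midpoint of $I$.

**Step 2: all transverse walls have the same left-to-right exponent, which is $\pm1$.** Fix a flat of $Y$, and take $\ell_0$ to be a branch line in it.

Let $p\in\ell_0$ be a corner of label $m\ge3$. Passing $p$ from left to right inside a half-plane of $Y$ bounded by $\ell_0$ gives a sequence of $m-1$ exponents. Two half-planes that form a flat give mutually reversed sequences, by Step 1. The two halves of our flat, together with a third half-plane, pairwise form flats. So the sequence is a palindrome.

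In (B4), any $m-1$ cyclically consecutive terms include at most one of the two distinguished terms $\pm k$. The terms on the two sides of a distinguished term have opposite signs. A palindromic block of length $m-1\geq 2$ is therefore constant, equal to $\pm1$. Thus all transverse walls through $p$ have one exponent $\varepsilon(p)=\pm1$. For a corner $p\in\ell_0$ of label 2, let $\varepsilon(p)$ be the sign of the exponent of its single transverse wall.

Let η be the exponent for crossing $\ell_1$ downwards. At a corner $u\in\ell_1$, cross $\ell_1$ downwards, pass below $u$ from left to right, and cross $\ell_1$ upwards. The resulting sequence $\eta,k_1,\dots,k_{m-1},-\eta$ changes sign exactly once. So the signs of the $k_i$ are monotone, in a direction that depends only on η.

By (†), $\varepsilon(p)$ is monotone along $\ell_0$. It is also $g$-periodic, so it is a constant ε.

Finally, let $p\in\ell_0$ have label 2, and let its transverse wall have exponent $k$. This wall is vertical and, by (†), meets $\ell_1$ in a corner of label 4 or 6. The two neighbouring walls at that corner meet $\ell_0$ obliquely, hence at corners of label at least 3. So $(\varepsilon,k,\varepsilon)$ occurs in a sequence from (B4), which forces $k=\varepsilon$.

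Any two tiles of $Y$ lie in a common flat, so ε does not depend on the flat. Interchanging left and right if necessary, assume $\varepsilon=1$. Following a generic horizontal line shows that $g$ or $g^{-1}$ is conjugate to a non-empty positive word. This proves (a).

**Step 3: reflections.** Let $\ell$ be a horizontal wall. Take two consecutive sides along $\ell$, meeting at a corner of type $\{s,t\}$ and label $m$. Let their types be $s$ and $s'\in\{s,t\}$, from left to right, and let $h,h'$ be the centres of the tiles above them in a flat.

By Step 2, $h'=hq$, where $q=tst\cdots$ has $m-1$ letters. The Artin relation reads $sq=qs'$, so $hsh^{-1}=h's'h'^{-1}$. Hence a single reflection $r_\ell$ of height 1 fixes $\ell$ pointwise. Since $g$ preserves $\ell$, it normalises $\langle r_\ell\rangle$. By height, $r_\ell\in E$.

The tree $T_0$ is simplicial. Its vertices are the horizontal walls, and its edges are the *strips* between consecutive walls. The Δ-tiles containing a given side in $\ell$ are permuted simply transitively by $\langle r_\ell\rangle$. So the same is true of the strips adjacent to $\ell$.

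Fix a strip Σ, and let $r_0,r_1$ be the reflections of its boundary walls. By Bass–Serre theory, they freely generate a free group that acts simply transitively on the strips. This group contains every $r_\ell$, so it is normal in $E$.

A reflection in $E$ fixes a point of $Y$, hence a horizontal line pointwise. That line must be a wall $\ell$, and the reflection is $r_\ell^{\pm1}$. This proves (b).

**Step 4: the centraliser.** We have $E=\langle r_0,r_1\rangle\rtimes\operatorname{Stab}_E(\Sigma)$.

An isometry of a strip or flat that preserves the tiling, types and exponents is induced by a unique element of $G$. Indeed, if it sends the centre $h$ to $h'$, it agrees with $h'h^{-1}$ on one tile, and then inductively on adjacent tiles. By uniqueness, commuting isometries give commuting elements.

It follows that $\operatorname{Stab}_E(\Sigma)$ is the group of all type-preserving symmetries of Σ that preserve the left-to-right direction. This group is discrete and torsion-free, so it is infinite cyclic, say $\langle w\rangle$.

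In Cases 1, 2, 4 and 5 it contains a glide reflection. In Case 1, shift by three tiles. In the other three cases, send a corner of maximal label to a nearest corner of the same type on the opposite wall. So $w$ interchanges $r_0$ and $r_1$, and
$$E=\langle w,r_0\mid [w^2,r_0]=1\rangle\cong DA_4 .$$

In Case 3, with notation as in (c), one boundary wall of Σ consists of sides of type $a$ and the other of sides of type $c$. So $w$ is a translation, and it commutes with $r_0$ and $r_1$. The sides crossed along Σ repeat the types $a,b,c,b$, so $w$ can be taken conjugate to $abcb$. This proves (c).

**Step 5: a second direction.** Crossing a wall $\ell$ from a strip Σ to $r_\ell\Sigma$ has exponent 1. So there is a flat $\Pi$ of $Y$ in which every upward crossing of a horizontal wall has exponent 1.

Let $m$ be the maximal label of Δ, and let $d$ be the direction at angle $\pi/m$ above the rightward horizontal. Some walls are parallel to $d$. Moving in direction $d$ crosses horizontal walls upwards, and crosses all remaining walls not parallel to $d$ from left to right. So all these crossings have exponent 1.

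By Step 4, a non-trivial type-preserving translation of Π in direction $d$ is induced by a hyperbolic element $g'\in E$. It moves each horizontal wall $\ell$ of Π, so by (∗) it does not commute with $r_\ell$.

The computation in Step 3 shows that two consecutive walls parallel to $d$ are fixed pointwise by reflections $r_0',r_1'\in C(g')$. By (∗) for $g'$ and ping-pong, they generate a non-abelian free group. Moreover, the axis of $r_0'r_1'$ in the tree associated with $g'$ contains both their fixed points. So $g'$ is big, and $Y(g')$ contains the strip between these two walls. Hence $g'$ is exotic. If $g$ is in Case 3, then $g'$ is in Case 2. This proves (d). ∎

## 4. Matching the dihedral parabolics

A *basis* of a group $G$ is the image of the standard generating set under an isomorphism from an Artin group to $G$. In Sections 4 and 5, $S$ and $S'$ are bases of one group $G$. Their graphs Γ and Λ are connected and two-dimensional, with at least three vertices. Prefixes, as in "$S'$-elliptic", indicate the basis used. Being big does not depend on a basis.

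**Lemma 4.1.** *A big $S$-reflection that is $S'$-elliptic is an $S'$-reflection.*

*Proof.* Its centraliser is $\mathbb Z\times F$, which is not a group $DA_m$. By Lemma 2.1(c), it is a power of an $S'$-reflection. The two have the same centraliser, and each generates its centre. ∎

**Lemma 4.2.** *Suppose $a\in S$ is $S'$-exotic. Then $a$ lies on a large edge of Γ. Moreover, some automorphism θ of $G$ fixes $S\setminus\{a\}$ pointwise and sends $a$ to an $S'$-reflection.*

*Proof.* Since $C(a)\not\cong DA_4$, Proposition 3.3 for $S'$ gives $C(a)=\langle a\rangle\times\langle r_0,r_1\rangle$, where $r_0,r_1$ are big $S'$-reflections. By Lemma 2.1(a), $\Gamma_a$ has at most two marked points.

The proposition also gives $g'\in C(a)$ with $C(g')\cong DA_4$. By Lemmas 2.1, 3.1 and 3.2, either $C(g')$ is an $S$-dihedral parabolic or $g'$ is $S$-exotic. Now $a\in C(g')$. By Lemma 2.1(b) or Proposition 3.3(b), $a$ is conjugate to an endpoint of a large edge of Γ. Therefore *$\Gamma_a$ has at most one marked point of label 2*.

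Neither $r_i$ is $S$-plain. Otherwise, by Lemma 3.1(b), $a$ would be conjugate to a vertex on two edges of label 2.

Suppose $r_i$ is $S$-elliptic. By Lemma 4.1 it is an $S$-reflection. It preserves $T_a$, so it fixes a point of $T_a$. As $r_i\notin\langle a\rangle$, this point is a rank 2 vertex, and its label is 2 by Lemma 2.1(b). Such vertices form at most one $C(a)$-orbit. But $r_0,r_1$ give a free basis of $C(a)/\langle a\rangle$, so they are not both conjugate into one cyclic subgroup of it.

Hence one of them, say $r$, is $S$-hyperbolic, and therefore $S$-exotic. Since $C(r)\cong\mathbb Z\times F$ and $r$ generates its centre, Proposition 3.3 for $S$ gives a triangle $\{a_1,b,c\}\subseteq\Gamma$ with the following properties:

- $m_{a_1c}=2$ and $m_{a_1b}=m_{bc}=4$;
- $r$ is conjugate to $(a_1bcb)^{\pm1}$;
- $a$ is conjugate to $a_1$ or $c$.

As $a_1bcb$ is conjugate to $cba_1b$, we may assume that $a$ is conjugate to $a_1$. The graph $\Gamma_{a_1}=\Gamma_a$ has at most two marked points, so $\operatorname{lk}(a_1)=\{b,c\}$. By (B1), $a=a_1$.

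Define $\theta(a)=(abcb)^{-1}$, and let θ fix the other generators. Only two relations need checking. First, $c\cdot abcb=a\cdot cbcb=abcb\cdot c$, so $\theta(a)$ commutes with $c$. Second, $b\theta(a)=(abc)^{-1}$ and
$$b(abc)^2=baba\cdot cbc=aba\cdot bcbc=aba\cdot cbcb=(abc)^2b .$$
So $(b\theta(a))^2$ commutes with $b$, which is the relation of label 4. Thus θ is an endomorphism.

We have $\theta^2(a)=z^{-1}az$, where $z=cbcb$ commutes with $b$ and $c$. So $\theta^2$ has an inverse, given by $a\mapsto zaz^{-1}$, and θ is an automorphism. Finally, $\theta(a)$ is conjugate to $r^{\pm1}$. ∎

*Remark.* For the $(2,4,4)$ triangle group itself, such automorphisms come from its description as a mapping class group [CC]. Note that θ sends $\langle a,b\rangle$ to $\langle b,abc\rangle$. The latter is not a dihedral parabolic, since its centre is generated by an element of height 6 rather than 4. For this reason we do not rely on the algebraic recognition of dihedral parabolics described in [V].

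Call two bases *compatible* if they have the same dihedral parabolics.

**Proposition 4.3.** *There is $\alpha\in\operatorname{Aut}(G)$ such that $\alpha(S)$ and $S'$ are compatible. If $S$ and $S'$ are compatible, no element of $S$ is $S'$-exotic.*

*Proof.* Applying Lemma 4.2 repeatedly, we may assume that no element of $S$ is $S'$-exotic. Let $P=C(z)$ be an $S$-dihedral parabolic. By Lemmas 2.1, 3.1 and 3.2, either $P$ is an $S'$-dihedral parabolic or $z$ is $S'$-exotic.

In the second case, Proposition 3.3(d) gives a non-central $S'$-exotic element $g'\in P$. By Lemma 2.1(c), $g'$ is a power of an $S$-reflection $r$, so $C(r)=C(g')$. In the Deligne complex of $S'$ we have $\operatorname{Min}(r)\subseteq\operatorname{Min}(g')$. Uniqueness of the minimal subtree gives $Y(r)=Y(g')$. So $r$ is $S'$-exotic, a contradiction.

Thus every $S$-dihedral parabolic is an $S'$-dihedral parabolic. By Lemma 2.1(d), Γ has at most as many large edges as Λ. By symmetry the numbers are equal, so the two families coincide.

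For the last statement, an $S'$-exotic element of $S$ lies on a large edge by Lemma 4.2. Compatibility would make it $S'$-elliptic. ∎

## 5. Matching the reflections

Call two bases *equivalent* if they are compatible and have the same reflections. Conjugating a basis, or inverting all its elements, gives an equivalent basis. Call $s\in S$ *bad* if it is not an $S'$-reflection.

**Proposition 5.1.** *Suppose that $S$ and $S'$ are compatible and that $S$ has a bad element. Then there are a basis $S_1$ equivalent to $S$ and $\alpha\in\operatorname{Aut}(G)$ such that $\alpha(S_1)$ is compatible with $S'$ and has fewer bad elements than $S$.*

In proving this we may replace $S'$ by an equivalent basis. We first locate the bad vertices.

**Lemma 5.2.** *A bad vertex $s$ is of one of the following kinds:*

1. *a leaf whose edge has even label at least 4;*
2. *a leaf whose edge has label 2;*
3. *a vertex of degree at least 2, with all its edges of label 2, such that $\operatorname{lk}(s)^\perp\ne\{s\}$.*

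*In particular, the neighbour of a leaf is not bad.*

*Proof.* If $s$ lies on a large edge, it is $S'$-elliptic. By Lemma 4.1 it is not big, so $\Gamma_s$ has only one marked point. As Γ is connected with at least three vertices, $s$ is of kind 1.

Suppose that all edges at $s$ have label 2, that $s$ has degree at least 2, and that $\operatorname{lk}(s)^\perp=\{s\}$. By Lemmas 2.1(a) and 3.1(c), the centraliser of $[C(s),C(s)]$ is $\langle s\rangle$. If $s$ were $S'$-plain, this centraliser would be non-abelian by Lemma 3.1(a). Also, $s$ is not $S'$-exotic, by Proposition 4.3. So $s$ is $S'$-elliptic, and it is not bad by Lemma 4.1.

Finally, the neighbour $t$ of a leaf has degree at least 2 and satisfies $\operatorname{lk}(t)^\perp\subseteq\{t\}$. ∎

For kinds 2 and 3 we use the following trees. Let $N\subset S$ be non-empty and discrete. Put
$$V=\{v\in N^\perp:\operatorname{lk}(v)=N\},$$
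and let $K_1,K_2,\dots$ be the components of $\Gamma-N$ other than the points of $V$. Then $G$ is the fundamental group of a graph of groups with:

- a central vertex with group $A_N$;
- for each $i$, an edge with group $A_N$ from the central vertex to a vertex with group $G_i=A_{K_i\cup N}$;
- for each $v\in V$, a loop at the central vertex, with stable letter $v$ centralising $A_N$.

Let $\mathcal T(S,N)$ be its Bass–Serre tree. It has a vertex $o$ with stabiliser $A_N$, and vertices $o_i$ with stabilisers $G_i$. The edges $[o,o_i]$ and $[o,vo]$ have stabiliser $A_N$. Every $S$-dihedral parabolic fixes a vertex. We use primes for the same objects built from $S'$.

**Lemma 5.3.** *Let $N\subset S$ and $N'\subset S'$ be non-empty and discrete, with $A_N=A_{N'}$. Consider the action of $G$ on $\mathcal T'=\mathcal T(S',N')$.*

(a) *If $s\in S$ has no fixed vertex, then all edges at $s$ have label 2, and either $s$ is a leaf or $\operatorname{lk}(s)\subseteq N$.*

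(b) *If two adjacent elements of $S$ each fix a vertex, they fix a common vertex.*

*Proof.* By compatibility, the endpoints of a large edge of Γ have a common fixed vertex. So do two commuting elliptic isometries of a tree. This proves (b) and the first part of (a).

If $s$ has no fixed vertex, then $A_{\operatorname{lk}(s)}$ centralises $s$, so it acts by translations on the axis of $s$. Its commutator subgroup fixes an edge, and is therefore conjugate into $A_N$. If $s$ is not a leaf, apply Lemma 3.1(d). ∎

We now prove Proposition 5.1 for each kind of bad vertex.

### 5.1. A leaf with even label at least 4

Let $s$ be the bad leaf and $t$ its neighbour. After conjugating $S'$, we have $A_{st}=A_{s't'}$ for an edge $\{s',t'\}$ of Λ with the same label. The vertex $t$ is not bad. By Lemma 2.1(b), after conjugating, inverting and renaming, we may assume $t=t'$.

The automorphism $s\mapsto s'$, $t\mapsto t$ of $A_{st}$ extends by the identity to
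$$G=A_{st}*_{\langle t\rangle}A_{S\setminus\{s\}}.$$
The extension preserves the dihedral parabolics and removes one bad element.

### 5.2. A leaf with label 2

Let $a$ be the neighbour of the bad leaf. It is not bad, so we may assume $a\in S'$.

We first arrange that *no cut vertex of Γ other than $a$ is conjugate to $a$*. Suppose $b$ is such a vertex, and let $K$ be a component of $\Gamma-b$ not containing $a$. A simple odd path from $b$ to $a$ avoids $K$, so $hbh^{-1}=a$ for some $h\in A_{S\setminus K}$. Then
$$G=A_{S\setminus K}*_{\langle a\rangle}hA_{K\cup\{b\}}h^{-1}.$$
So replacing $K$ by $hKh^{-1}$ gives an equivalent basis, with the same number of bad elements. In its graph, $K$ is attached at $a$ instead of $b$. The degree of $a$ increases, so the process terminates. Do the same for $S'$.

Now take $N=N'=\{a\}$. The bad leaf lies in $V$.

*Every $s\in S\setminus V$ fixes a vertex of $\mathcal T'$.* By Lemma 5.3(a), we need only consider a leaf $s$ joined by an edge of label 2 to some $b\neq a$. The vertex $b$ has a fixed vertex, by the same lemma. It is a cut vertex, so it is not conjugate to $a$. By height, it fixes no edge. So its fixed vertex is unique, and is also fixed by $s$.

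*Every $G_i$ fixes a vertex of $\mathcal T'$.* Otherwise, by Helly's property, two elements $s,t\in K_i\cup\{a\}$ have disjoint fixed trees. Let $e$ be an edge between these trees. Its stabiliser is conjugate to $\langle a\rangle$. So it contains at most one element $b$ of $S$, which is then conjugate to $a$ and different from $s$ and $t$.

There is a path from $s$ to $t$ in $\Gamma-V$ avoiding any such $b$. If $b=a$, this is because $K_i$ is connected. If $b\ne a$, it is because $b$ is not a cut vertex and $V$ consists of leaves. Along this path, consecutive fixed trees meet by Lemma 5.3(b), and none contains $e$. This is a contradiction.

The group $G_i$ is not cyclic, so its fixed vertex is unique and has the form $g_io_j'$. Choose $g_i$ so that $g_i[o',o_j']$ is the last edge of the path from $o'$ to this vertex. The element $a$ fixes that path, so $g_i^{-1}ag_i\in\langle a\rangle$. By height, $g_i\in C(a)$.

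Thus $G_i\le g_iG_j'g_i^{-1}$. Symmetrically, each $G_j'$ fixes a vertex of $\mathcal T(S,N)$, and $o_i$ is the only vertex of that tree fixed by $G_i$. So the inclusions are equalities, and $i\mapsto j$ is a bijection.

The quotient of $G$ by the normal closure of $a$ and all the $G_i$ is free on $V$, and also free on $V'$. So $|V|=|V'|$.

Define α on $G_i$ by $x\mapsto g_i^{-1}xg_i$, let it fix $a$, and let it map $V$ bijectively to $V'$. This identifies the two graphs of groups, so it is an automorphism of $G$. It sends each dihedral parabolic, and each generator outside $V$, to a conjugate of itself. It sends $V$ into $S'$. Hence the number of bad elements drops.

### 5.3. A vertex of the third kind

Let $v$ be the bad vertex, and put $N=\operatorname{lk}(v)$ and $X=N^\perp$. Both sets are discrete with at least two elements, and $X^\perp=N$.

**The subgroups $A_N$ and $A_X$ are standard for a conjugate of $S'$.** Choose $x\in X\setminus\{v\}$ and put $g=vxv^{-1}x^{-1}$. By Lemma 3.1(a), $C(g)$ is the product of a cyclic group with $A_N$. So $g$ is big. Being a commutator, it has $S'$-height zero. By Lemma 2.1(c), Lemma 3.2 and Proposition 3.3(a), it is $S'$-plain.

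Conjugate $S'$ so that $g$ is a plain word in $S'$, with support $Z$. Put $N'=Z^\perp$, which has at least two elements because $g$ is big. Put $X'=N'^\perp\supseteq Z$, so that $X'^\perp=N'$. We have
$$[A_N,A_N]=[C(g),C(g)]=[A_{N'},A_{N'}].$$
Taking centralisers twice and using Lemma 3.1(c), we obtain
$$M:=A_X=A_{X'},\qquad L:=A_N=A_{N'}.$$

**Matching free factors of $M$.** Number the components so that $X_i=X\cap K_i$ is non-empty exactly for $i\le n$, and do likewise for $S'$. Then
$$M=A_{X_1}*\cdots*A_{X_n}*A_V=A_{X_1'}*\cdots*A_{X_{n'}'}*A_{V'}.$$
We claim that each $A_{X_i}$ is conjugate in $M$ into some $A_{X_j'}$.

Let $U\subseteq\mathcal T'$ be the union of the $M$-translates of the edges $[o',o_j']$ for $j\le n'$ and $[o',v'o']$ for $v'\in V'$. It is connected, because $X'$ generates $M$. Since $M$ centralises $L$, every edge of $U$ has stabiliser exactly $L$ in $G$. By (B1), the non-trivial stabilisers in $M$ of vertices of $U$ are the conjugates of the $A_{X_j'}$.

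Fix $i\le n$. The component $K_i$ has at least two vertices, since it meets $X\setminus V$. Let $s\in K_i$ be a vertex that is not a leaf of Γ. It has a neighbour outside $N$, so it fixes a vertex of $\mathcal T'$ by Lemma 5.3(a). As $s\notin L$, it fixes no edge of $U$. So the nearest-point projection of its fixed tree to $U$ is a single vertex $p(s)$.

By Lemma 5.3(b), $p(s)=p(t)$ when two such vertices $s,t$ are adjacent. Any two elements of $X_i$ are joined by a path in $K_i$ containing no leaf of Γ. So $p$ is constant on $X_i$. Each $x\in X_i$ preserves $U$, and therefore fixes $p(x)$. This proves the claim.

The same argument applies with $S$ and $S'$ interchanged. The factors of a free product form a malnormal family. So $n=n'$ and, after renumbering,
$$g_iA_{X_i}g_i^{-1}=A_{X_i'}\qquad\text{for some } g_i\in M.$$
Comparing ranks gives $|V|=|V'|$.

**The automorphism.** Let $\beta\in\operatorname{Aut}(M)$ act as conjugation by $g_i$ on $A_{X_i}$ and map $V$ bijectively to $V'$. Define α on generators by
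$$\alpha(s)=\begin{cases}g_isg_i^{-1}&s\in K_i,\ i\le n,\\ \beta(s)&s\in V,\\ s&\text{otherwise.}\end{cases}$$
Since $M$ commutes with $N$, all defining relations are preserved. So α is an endomorphism of $G$ extending β.

The inverse $\beta^{-1}$ acts on $A_{X_i}$ as conjugation by $h_i=\beta^{-1}(g_i)^{-1}$. It extends in the same way to an endomorphism $\bar\alpha$. The identities $\beta^{-1}(g_i)h_i=1=\beta(h_i)g_i$ show that $\bar\alpha$ is inverse to α.

The automorphism α sends each dihedral parabolic, and each generator outside $V$, to a conjugate of itself. It sends $V$, which contains $v$, into $S'$. This completes the proof of Proposition 5.1. ∎

## 6. Proofs of the main results

### Proof of Theorem B

By (B2), Λ is two-dimensional.

The Artin group of a connected two-dimensional graph is freely indecomposable. Indeed, consider an action on a tree with trivial edge stabilisers. Each $A_{st}$ is torsion-free and non-cyclic, with non-trivial centre, so it fixes a vertex. Each generator fixes at most one vertex. So if the graph has an edge, connectedness gives a global fixed vertex. By the uniqueness of Grushko decompositions, we may therefore assume that Γ and Λ are connected. Regard their vertex sets as bases $S,S'$ of one group $G$.

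Suppose that one of the graphs, say Γ, has at most two vertices. If $G$ is abelian, both graphs are complete with all labels 2, and they have the same number of vertices. Otherwise $G=DA_m=C(z)$, and $G$ has no non-central big element. By Proposition 3.3(d), $z$ is not $S'$-exotic. By Lemmas 2.1, 3.1 and 3.2, $G$ is then an $S'$-dihedral parabolic, so Λ is a single edge of label $m$. In both cases $\Gamma\cong\Lambda$, and we are done.

In the remaining case, apply Proposition 4.3 and then apply Proposition 5.1 repeatedly. Automorphisms preserve equivalence of bases. So we obtain $\alpha\in\operatorname{Aut}(G)$ such that $\alpha(S)$ is compatible with $S'$ and consists of $S'$-reflections.

Since $\alpha(S)$ generates the abelianisation, (B1) shows that every element of $S'$ is conjugate to an element of $\alpha(S)$ or to the inverse of one. So $\alpha(S)$ and $S'$ have the same reflections. ∎

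### Proof of Theorem A

Two Coxeter generating sets of a group $W$ are *angle-compatible* if every subset of one that has at most two elements and generates a finite group is conjugate to a subset of the other.

Let $J$ be a non-empty irreducible subset of a Coxeter generating set $S$, generating a finite group with longest element $w_J$. Suppose $S=K\sqcup J\sqcup J^\perp\sqcup L$, with no edge between $K$ and $L$. Replacing $L$ by $w_JLw_J$ is an *elementary twist*. We use the following result.

**Theorem** (Fioravanti [F, Theorem A]). *Any two angle-compatible finite Coxeter generating sets of a group differ by a finite sequence of elementary twists and a conjugation.*

Przytycki [Pr] had proved this when every clique generates a finite group and all twist-equivalent generating sets admit only twists with $|J|\le2$. That case includes all triangle-free graphs.

Suppose $A_\Gamma\cong A_\Lambda$. By Theorem B, we may take $S,S'$ to be equivalent bases of one group $G$. Let $W$ be the quotient of $G$ by the squares of all reflections. Then $S$ and $S'$ project to Coxeter generating sets of $W$ with the same reflections. We check angle-compatibility for an edge $\{s,t\}$ of Γ, writing bars for images in $W$.

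*Label 2.* Every finite subgroup of a Coxeter group is conjugate into a finite standard parabolic subgroup. By two-dimensionality, $\langle\bar s,\bar t\rangle$ is a maximal finite subgroup of $W$. It has order 4, so it is conjugate to $\langle\bar s',\bar t'\rangle$ for an edge of Λ of label 2. Each of these groups contains exactly two reflections. So the pairs are conjugate.

*Label $m\ge3$.* After conjugation, $A_{st}=A_{s't'}$ for an edge of Λ of label $m$. Comparing centres gives $(st)^{m'}=(s't')^{\pm m'}$. In the central quotient, $st$ has order $m'$. By the free product decomposition in (B3), $st$ is conjugate in $A_{st}$ to a power of $s't'$, and the exponent must be $\pm1$.

Hence $\bar s,\bar t$ are reflections of the dihedral group $\langle\bar s',\bar t'\rangle$ with $\bar s\bar t=(\bar s'\bar t')^{\pm1}$. Their mirrors meet at angle $\pi/m$, so they bound a chamber. Thus $\{\bar s,\bar t\}$ is conjugate to $\{\bar s',\bar t'\}$.

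The two Coxeter generating sets therefore differ by elementary twists and a conjugation. In a two-dimensional graph, $J$ is a vertex or a large edge.

- If $J$ is a vertex or an even edge, then $w_J$ centralises $J\cup J^\perp$, and the labelled graph does not change.
- If $J$ is an odd edge, then $J^\perp=\emptyset$ and $w_J$ interchanges its endpoints. The graph changes by a twist in the sense of Section 1, and remains two-dimensional.

So Γ and Λ are twist equivalent. The converse is in [BMMN]. Decidability follows because a twist equivalence class is finite and can be listed. ∎

### Proof of Corollary C

If one of the graphs has no spherical triangle, they are twist equivalent by Theorem A. So it suffices to consider one twist, along $\{s,t\}$ with partition $K\sqcup L$.

Statement (1) is immediate. An induced cycle cannot meet both $K$ and $L$, since $\{s,t\}$ would then be a chord. The twist preserves the labelled isomorphism types of the subgraphs induced on $K\cup\{s,t\}$ and on $L\cup\{s,t\}$. This proves (2).

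Give large edges weight 2 and the other edges weight 1. A chord weighs no more than either arc that it cuts off. So the weighted girth is attained on an induced cycle, and (3) follows from (2).

Under the hypothesis of (4), the rest of the component of $\{s,t\}$ lies entirely in $K$ or entirely in $L$. So every twist yields an isomorphic labelled graph. ∎

## References

- [Ba] A. Baudisch, *Subgroups of semifree groups*, Acta Math. Acad. Sci. Hungar. 38 (1981).
- [BMMN] N. Brady, J. McCammond, B. Mühlherr, W. Neumann, *Rigidity of Coxeter groups and Artin groups*, Geom. Dedicata 94 (2002).
- [Br] M. Bridson, *On the semisimplicity of polyhedral isometries*, Proc. Amer. Math. Soc. 127 (1999).
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [Ch] R. Charney, *Problems related to Artin groups*, problem list.
- [CC] R. Charney, J. Crisp, *Automorphism groups of some affine and finite type Artin groups*, Math. Res. Lett. 12 (2005).
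- [CD] R. Charney, M. Davis, *The K(π,1)-problem for hyperplane complements associated to infinite reflection groups*, J. Amer. Math. Soc. 8 (1995).
- [Cr] J. Crisp, *Automorphisms and abstract commensurators of 2-dimensional Artin groups*, Geom. Topol. 9 (2005).
- [CM] M. Culler, J. Morgan, *Group actions on ℝ-trees*, Proc. London Math. Soc. 55 (1987).
- [Dr] C. Droms, *Isomorphisms of graph groups*, Proc. Amer. Math. Soc. 100 (1987).
- [F] E. Fioravanti, *The Twist Conjecture and the Isomorphism Problem for Coxeter groups*, arXiv:2608.28348.
- [HNRSV] S. Hughes, T. Ng, K. Ragosta, N. Scherich, Y. Verberne, *Spherical and affine Artin groups, finite quotients, and the isomorphism problem*, arXiv:2609.27171.
- [JMS] O. Jones, G. Mangioni, G. Sartori, *JSJ splittings for all Artin groups*, arXiv:2506.17157.
- [La] M. Laurence, *A generating set for the automorphism group of a graph group*, J. London Math. Soc. 52 (1995).
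- [MP1] A. Martin, P. Przytycki, *Acylindrical actions for two-dimensional Artin groups of hyperbolic type*, arXiv:1906.03154.
- [MP2] A. Martin, P. Przytycki, *Abelian subgroups of two-dimensional Artin groups*, arXiv:2007.08288.
- [MV] A. Martin, N. Vaskou, *Characterising large-type Artin groups*, arXiv:2305.05702.
- [Pa] L. Paris, *Artin groups of spherical type up to isomorphism*, J. Algebra 281 (2004).
- [Pr] P. Przytycki, *Dihedral twists in the Twist Conjecture*, Innov. Incidence Geom. 20 (2023).
- [S] G. Sartori, *Isomorphism invariance of the girth of Artin groups*, arXiv:2601.05078.
- [vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, thesis, Nijmegen, 1983.
- [V] N. Vaskou, *The isomorphism problem for large-type Artin groups*, arXiv:2201.08329.
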